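\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\cA{\mathscr{A}}
\newcommand\cB{\mathscr{B}}
\newcommand\cH{\mathscr{H}}
\newcommand\cL{\mathscr{L}}
\newcommand\cN{\mathscr{N}}
\newcommand\cP{\mathscr{P}}
\newcommand\cR{\mathscr{R}}
\newcommand\cS{\mathscr{S}}
\newcommand\hR{\mathfrak{h}^1_{\cR}}
\newcommand\at{\mathrm{at}}
\newcommand\e{\mathrm{e}}
\newcommand\dd{\,\mathrm{d}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Dimension-free characterisations of Hardy spaces]{Dimension-free atomic and maximal characterisations of Hardy spaces on manifolds with curvature bounded below}
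\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cL$ be the Laplacian of a complete weighted Riemannian manifold whose Bakry--\'Emery Ricci tensor is at least $-\kappa^2$. We characterise the integrable functions $f$ with integrable Riesz transform $\nabla(\kappa^2+\cL)^{-1/2}f$ by an atomic decomposition, by a maximal function and by a pointwise inequality. All the constants are absolute. No doubling condition, even a local one, is assumed, so the Gauss measure is included. In $\RR^n$ we obtain an atomic decomposition of $H^1$, and the Stein--Weiss bound for the radial Poisson maximal function, with constants independent of $n$. The main tool is an inequality that bounds the entropy of a positive function in terms of its Riesz transform.
\end{abstract}

\maketitle

\section{Introduction}

The Hardy space $H^1(\RR^n)$ consists of the integrable functions $f$ whose Riesz transform $Rf=\nabla(-\Delta)^{-1/2}f$ is integrable. E.~M.~Stein and G.~Weiss \cite{SW} proved that
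\begin{equation}\label{eq:SW}
\Big\|\sup_{t>0}|\cP_tf|\Big\|_1\le C_n\big(\|f\|_1+\|Rf\|_1\big),
\end{equation}
where $\cP_t$ is the Poisson semigroup and the vector $Rf$ is measured by its Euclidean length. C.~Fefferman and Stein \cite{FS} proved the converse, and the atomic description followed (see \cite{CW}). D.~Goldberg \cite{G} obtained the corresponding results for the local space $\mathfrak h^1(\RR^n)$.

The local theory has been carried over to manifolds that need not be doubling. Suppose that $M$ has positive injectivity radius and Ricci curvature bounded below, and let $\mathfrak h^1(M)$ be the atomic space of \cite{T,MVo}. A.~Martini, S.~Meda and M.~Vallarino \cite{MMV} characterised $\mathfrak h^1(M)$ by radial maximal functions, and asked how much further such characterisations extend. Meda and G.~Veronelli \cite{MVe} used their theorem to characterise $\mathfrak h^1(M)$ by a local Riesz transform; see also \cite{MMVV}.

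These arguments depend on the dimension in two ways. They use coverings by balls, hence local doubling. They also use the subharmonicity of a power $q<1$ of the gradient of a harmonic function, where $q\ge(n-1)/n$; in \eqref{eq:SW} this gives a constant of order $n$. The Gauss measure shows what is lost without these tools. Its Riesz transform does not map the atomic space of \cite{MM} into $L^1$ when $n\geq2$ \cite{MMS}. It does map the spaces of \cite{P,Br} into $L^1$, but we know of no earlier description of the space that it defines.

For $1<p<\infty$ the situation is much better. Let $M$ be a complete connected Riemannian manifold with distance $d$, let $V\in C^\infty(M)$, and set $\mu=\e^{-V}\mathrm{vol}$ and $\cL=-\Delta+\nabla V\cdot\nabla$. Assume only that, for some $\kappa>0$,
\begin{equation}\label{eq:curv}
\Ric+\Hess V\ge-\kappa^2,
\end{equation}
and write
\[
\cA=(\kappa^2+\cL)^{1/2},\qquad \cR=\nabla\cA^{-1}.
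\]
D.~Bakry \cite{Ba} proved that $\cR$ is bounded on $L^p(\mu)$, with a bound depending on $p$ alone. A dimension-free weak type $(1,1)$ estimate was found recently by Y.~Ouyang, D.~Spector and C.~Stockdale \cite{OSS} in $\RR^n$, and by R.~Chen, R.~Jiang, B.~Li and H.-Q.~Li \cite{CJLL} on all complete manifolds. Is there a theory of Hardy spaces under \eqref{eq:curv} alone, with constants that do not see the dimension?

We show that there is. Our \emph{atoms} are the functions $\cA w$, where $w$ vanishes outside a measurable set $\Omega$ of finite measure and
\[
\big(|\nabla w|^2+\kappa^2w^2\big)^{1/2}\le\mu(\Omega)^{-1}.
\]
The shape of $\Omega$ is arbitrary. Our \emph{maximal function} is built from the heat kernel $h_s$:
\begin{equation}\label{eq:N}
\cN g(x)=\sup_{0<t\le\kappa^{-2}}t^{-3/2}\int_0^t\!\int_Mh_s(x,y)\,|g(y)-g(x)|\dd\mu(y)\dd s .
\end{equation}
Finally, $\|g\|_{M^{1,1}}$ is the infimum of $\|\rho\|_1$ over all $\rho\ge\kappa|g|$ such that
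\begin{equation}\label{eq:Haj}
|g(x)-g(y)|\le d(x,y)\,\big(\rho(x)+\rho(y)\big)
\end{equation}
for $x,y$ outside a null set. This is a norm on the space of P.~Haj\l asz \cite{Ha}. The main result, Theorem~\ref{thm:main}, states that, for $f\in L^1(\mu)$ and $g=\cA^{-1}f$,
\begin{equation}\label{eq:main}
\|f\|_1+\|\cR f\|_1\ \asymp\ \|f\|_{\at,\infty}\ \asymp\ \|\cN g\|_1+\kappa\|g\|_1\ \asymp\ \|g\|_{M^{1,1}}
\end{equation}
\emph{with absolute constants}, where $\|f\|_{\at,\infty}$ is the atomic norm. It applies to all complete manifolds with Ricci curvature bounded below, whatever their injectivity radius, and to all smooth positive log-concave densities on $\RR^n$.

To our knowledge the result is new already for the Lebesgue measure. Letting $\kappa\to0$, we obtain in Section~\ref{s:poisson} a dimension-free atomic decomposition of $H^1(\RR^n)$, and we show that \emph{\eqref{eq:SW} holds with a constant independent of $n$}. We also show that $\cN$ cannot be traded for either of the classical radial maximal functions. The constant in the converse of \eqref{eq:SW} is at least $c\sqrt n$, and the constant in the analogue of \eqref{eq:SW} for the heat semigroup is at least $cn^{1/4}$.

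The objects in \eqref{eq:main} have antecedents. Atoms in the range of an operator appear in \cite{HM}, among other places, and \eqref{eq:N} is a semigroup version of a maximal function of A.~P.~Calder\'on \cite{Ca}. The Haj\l asz space was identified with a Hardy--Sobolev space by P.~Koskela and E.~Saksman \cite{KS} in $\RR^n$, and by N.~Badr and G.~Dafni \cite{BD} on doubling manifolds with a Poincar\'e inequality. For $p>1$, L.~Ambrosio, E.~Bru\`e and D.~Trevisan \cite{ABT} proved \eqref{eq:Haj} with dimension-free $L^p$ bounds on $\rho$ in Gaussian spaces, and also treated $\mathrm{RCD}(K,\infty)$ spaces. They rely on maximal theorems that fail in $L^1$.

The difficult step in \eqref{eq:main} is to produce atoms from the integrability of $f$ and $\cR f$. We iterate the obstacle decomposition of \cite{OSS,CJLL} along a geometric sequence of heights. Each step yields an atom with coefficient at most $C\|f\|_1$, and the problem is to sum these coefficients. Our substitute for subharmonicity is an entropy inequality, proved in Section~\ref{s:entropy}. For nonnegative curvature and a probability measure, it takes formally the shape
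\[
\int\phi\log\phi\dd\mu\le2\int\frac{|\nabla\cL^{-1/2}\phi|^2}{\phi}\dd\mu\qquad\Big(\phi>0,\ \int\phi\dd\mu=1\Big)
\]
of a logarithmic Sobolev inequality of order zero. It forces a fixed part of the Riesz transform of a bounded nonnegative function to live where that function is below half its maximum. On most of that set the obstacle decomposition has not altered the Riesz transform. This lets us charge each coefficient to $\cR f$ or to a loss of $L^1$ norm, as we do in Section~\ref{s:main}.

We leave open the true order of growth of the two constants that we bound from below. Nor do we decide for which measures that fail to be locally doubling the local Poisson maximal function defines the same space as $\cR$.

\medskip

Throughout, $C$ and $c$ are positive \emph{absolute} constants, not necessarily the same at each occurrence. They depend neither on $M$, $V$ and $\kappa$ nor on the dimension. We write $X\asymp Y$ when $cX\le Y\le CX$. Functions are real-valued.

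\section{Background on semigroups and Hardy-type spaces}

We fix $M$, $V$ and $\kappa>0$ satisfying \eqref{eq:curv}. The spaces $L^p$ and $W^{1,p}$ and all integrals over subsets of $M$ refer to $\mu$. We often use the \emph{locality} of the gradient: if $u\in W^{1,1}_{\mathrm{loc}}$, then $\nabla u=0$ a.e.\ on $\{u=0\}$. The following facts about $\cL$ and $\cH_t=\e^{-t\cL}$ are known.

\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The operator $\cL$ is essentially self-adjoint on $C_c^\infty(M)$, which is dense in $W^{1,2}$. The domain of $\cL^{1/2}$ is $W^{1,2}$, and $\|\cL^{1/2}u\|_2=\|\nabla u\|_2$. The kernel $h_t$ of $\cH_t$ is smooth, positive and symmetric, and $\cH_t1=1$ (see \cite{Ba} and \cite[Section 3.2]{BGL}).
\item\label{en:grad} For $u\in W^{1,2}$ and $\psi\in C_c^\infty(M)$,
\begin{align*}
|\nabla\cH_tu|&\le\e^{\kappa^2t}\,\cH_t|\nabla u| &&(t>0),\\
\|\nabla\cH_t\psi\|_\infty&\le2t^{-1/2}\|\psi\|_\infty &&(0<t\le\kappa^{-2})
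\end{align*}
(see \cite[Theorems 3.2.4 and 4.7.2]{BGL}).
\item\label{en:L4} $\|\cR\phi\|_4\le C\|\phi\|_4$ (see \cite{Ba}, and \cite{CD} for an explicit constant).
\item\label{en:max} $\|\sup_{t>0}|\cH_t\phi|\|_2\le C\|\phi\|_2$ (see \cite[Chapter III]{S1}).
\end{enumerate}
By (a), $\|\cA u\|_2^2=\|\nabla u\|_2^2+\kappa^2\|u\|_2^2$, so $\cR$ is a contraction on $L^2$.

The semigroups $\cP_t=\e^{-t\cL^{1/2}}$ and $\cS_t=\e^{-t\cA}$ are given by
\begin{equation}\label{eq:sub}
\begin{gathered}
\cP_t=\int_0^\infty\sigma_t(s)\,\cH_s\dd s,\qquad
\cS_t=\int_0^\infty\sigma_t(s)\,\e^{-\kappa^2s}\,\cH_s\dd s,\\
\sigma_t(s)=\frac{t}{2\sqrt\pi}\,s^{-3/2}\,\e^{-t^2/(4s)} .
\end{gathered}
\end{equation}
Hence they are positive and symmetric, they satisfy \ref{en:max}, $\cP_t1=1$, $\cS_t1=\e^{-\kappa t}$, and
\begin{equation}\label{eq:gradS}
|\nabla\cS_tu|\le\cP_t|\nabla u|\qquad\forall u\in W^{1,2}.
\end{equation}
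On $L^1$ we understand $-\cL^{1/2}$ and $-\cA$ as the generators of these semigroups. The operator $\kappa\cA^{-1}=\kappa\int_0^\infty\cS_t\dd t$ is a positive contraction on every $L^p$. On $L^1$ it is injective and preserves integrals. For $f\in L^1$, $\cR f$ is the distributional gradient of $\cA^{-1}f$.

The positive operator
\[
\cB=\frac1{2\sqrt\pi}\int_0^\infty(1-\e^{-\kappa^2s})\,\cH_s\,s^{-3/2}\dd s
\]
has norm at most $\kappa$ on every $L^p$. By \eqref{eq:sub},
\begin{equation}\label{eq:PS}
0\le\cP_t\phi-\cS_t\phi\le t\,\cB\phi\qquad\text{if }\phi\ge0,
\end{equation}
and $(\cP_t-\cS_t)/t\to\cB$ in norm as $t\to0$. Thus $\cA=\cL^{1/2}+\cB$, both on $L^1$ and on $L^2$.

\begin{definition}
The \emph{local Riesz--Hardy space} $\hR$ consists of the $f\in L^1$ for which $\cR f$ is an integrable vector field. We set $\|f\|_{\hR}=\|f\|_1+\|\cR f\|_1$ for such $f$, and $\|f\|_{\hR}=\infty$ otherwise.
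\end{definition}

\begin{definition}
Let $p\in\{2,\infty\}$. A \emph{$p$-atom} is a function $a=\cA w$, where $w\in W^{1,2}$ vanishes outside a measurable set $\Omega$ with $0<\mu(\Omega)<\infty$, and
\[
\big\|(|\nabla w|^2+\kappa^2w^2)^{1/2}\big\|_p\le\mu(\Omega)^{1/p-1}.
\]
For $f\in L^1$, $\|f\|_{\at,p}\in[0,\infty]$ is the infimum of $\sum_j|c_j|$ over all representations $f=\sum_jc_ja_j$ in $L^1$ with $p$-atoms $a_j$.
\end{definition}

For $p=2$ the size condition reads $\|a\|_2\le\mu(\Omega)^{-1/2}$. By locality, every $\infty$-atom is a $2$-atom. Atoms are in general not supported in $\Omega$. The next lemma controls their tails by conservation of mass, with no kernel estimates.

\begin{lemma}\label{lem:atom}
If $w\in W^{1,2}$ vanishes outside a set $\Omega$ of finite measure, then
\begin{align*}
\|\nabla w\|_1+\|\cL^{1/2}w\|_1+\Big\|\sup_{t>0}|\cP_t\cL^{1/2}w|\Big\|_1+\|\cN w\|_1&\le C\mu(\Omega)^{1/2}\|\nabla w\|_2,\\
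\|\cA w\|_1+\Big\|\sup_{t>0}|\cS_t\cA w|\Big\|_1&\le C\mu(\Omega)^{1/2}\|\cA w\|_2 .
\end{align*}
\end{lemma}

\begin{proof}
The bound for $\nabla w$ follows from locality. The functions $\cL^{1/2}w$ and $\cA w$ are dominated a.e.\ by their maximal functions. So it is enough to treat the three maximal functions.

We first work on $\Omega^c$. By \eqref{eq:sub}, as $t\downarrow0$ the functions $t^{-1}\cP_t|w|$ increase to
\[
J=\frac1{2\sqrt\pi}\int_0^\infty\cH_s|w|\,s^{-3/2}\dd s .
\]
Since $w\in L^1$ and $\cP_t$ preserves integrals,
\[
\int_{\Omega^c}\cP_t|w|=\int_\Omega\big(|w|-\cP_t|w|\big)\le t\,\mu(\Omega)^{1/2}\,\big\|\cL^{1/2}|w|\big\|_2 .
\]
Therefore $\int_{\Omega^c}J\le\mu(\Omega)^{1/2}\|\nabla w\|_2$. Now $|\partial_t\sigma_t(s)|\le s^{-3/2}/(2\sqrt\pi)$, because $|1-2y|\e^{-y}\le1$ for $y\ge0$. Hence $\cP_t\cL^{1/2}w=-\partial_t\cP_tw$ and $\cS_t\cA w=-\partial_t\cS_tw$ are bounded in modulus by $J$. Also $\cN w\le2\sqrt\pi J$ on $\Omega^c$, since $w$ vanishes there.

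On $\Omega$ we use the Cauchy--Schwarz inequality. In view of \ref{en:max}, it remains to show that $\|\cN w\|_2\le C\|\nabla w\|_2$. Let $u,\psi\in C_c^\infty(M)$, $|\psi|\le1$ and $t\le\kappa^{-2}$. By the usual covariance identity (cf.\ \cite[Section 4.7]{BGL}) and \ref{en:grad},
\[
\cH_t(u\psi)-\cH_tu\,\cH_t\psi=2\int_0^t\cH_{t-s}(\nabla\cH_su\cdot\nabla\cH_s\psi)\dd s\le C\sqrt t\,\cH_t|\nabla u|.
\]
Taking the supremum over $\psi$ at a point $x$, and letting $u\to w$ in $W^{1,2}$, we get
\[
\int_Mh_t(x,y)\,|w(y)-\cH_tw(x)|\dd\mu(y)\le C\sqrt t\,\cH_t|\nabla w|(x).
\]
By the triangle and Cauchy--Schwarz inequalities,
\[
\cN w\le C\sup_{s>0}\cH_s|\nabla w|+\Big(\int_0^\infty|\cH_sw-w|^2\,\frac{\mathrm ds}{s^2}\Big)^{1/2}.
\]
Both terms have $L^2$ norm at most $C\|\nabla w\|_2$, by \ref{en:max} and the spectral theorem.
\end{proof}

\begin{corollary}\label{cor:easy}
For all $f\in L^1$,
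\[
\|f\|_{\hR}+\|\cN\cA^{-1}f\|_1+\Big\|\sup_{t>0}|\cS_tf|\Big\|_1\le C\|f\|_{\at,2}.
\]
\end{corollary}

\begin{proof}
Let $f=\sum_jc_j\cA w_j$ with $2$-atoms $\cA w_j$ and $\sum_j|c_j|<\infty$. Since $\|\nabla w_j\|_1\le1$ and $\kappa\|w_j\|_1\le1$, the series $\cA^{-1}f=\sum_jc_jw_j$ converges absolutely in $W^{1,1}$ and a.e. Now use subadditivity and Lemma~\ref{lem:atom}.
\end{proof}

\section{Interlude: An entropy inequality for the Riesz transform}\label{s:entropy}

For $\eta>0$ and $s\ge0$ put
\[
\Phi_\eta(s)=(s+\eta)\log(1+s/\eta)-s .
\]
Then $\Phi_\eta(0)=0$, $\Phi_\eta'(s)=\log(1+s/\eta)$ and $\Phi_\eta''(s)=1/(s+\eta)$.

\begin{theorem}\label{thm:entropy}
Let $\eta\in(0,1/2]$, and let $\phi\in L^2$ satisfy $0\le\phi\le1$. Then
\[
\int_M\Phi_\eta(\phi)\le2\int_M\frac{|\cR\phi|^2}{\phi+\eta}+\frac{\kappa}{\eta^2}\,\|\cA^{-1}\phi\|_2\,\|\phi\|_2 .
\]
\end{theorem}

The proof is given in Section~\ref{ss:entropy}. What matters is that the factor $2$ does not depend on $\eta$, whereas $\Phi_\eta(1)\to\infty$ as $\eta\to0$. This has the following consequence, which is all we shall use.

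\begin{corollary}\label{cor:key}
Let $\lambda>0$, and let $\phi\in L^2$ satisfy $0\le\phi\le\lambda$. Then
\[
\|\phi\|_2^2\le C\int_{\{\phi\le\lambda/2\}}\min\{|\cR\phi|,\lambda\}^2+C\kappa^2\|\cA^{-1}\phi\|_2^2 .
\]
\end{corollary}

\begin{proof}
We may assume that $\lambda=1$. Set $G=\{\phi\le1/2\}$ and $I=\int_G\min\{|\cR\phi|,1\}^2$, and take $\eta=\e^{-7}$. The function $\Phi_\eta(s)/s^2=\int_0^1(1-r)(rs+\eta)^{-1}\dd r$ is decreasing and $\Phi_\eta(1)\ge6$, so $\Phi_\eta(\phi)\ge6\phi^2$. On the other hand,
\[
2\int_{G^c}\frac{|\cR\phi|^2}{\phi+\eta}\le4\|\cR\phi\|_2^2\le4\|\phi\|_2^2 .
\]
Theorem~\ref{thm:entropy} therefore gives
\[
\|\phi\|_2^2\le C\int_G|\cR\phi|^2+C\kappa\|\cA^{-1}\phi\|_2\|\phi\|_2 .
\]
The set $G\cap\{|\cR\phi|>1\}$ has measure at most $I$, and $\|\phi\|_4^2\le\|\phi\|_2$. Thus, by \ref{en:L4},
\[
\int_G|\cR\phi|^2\le I+I^{1/2}\|\cR\phi\|_4^2\le I+CI^{1/2}\|\phi\|_2 .
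\]
Young's inequality concludes the proof.
\end{proof}

\subsection{Proof of the entropy inequality}\label{ss:entropy}

As in the proof of the logarithmic Sobolev inequality by Bakry and M.~\'Emery \cite{BE}, we differentiate the entropy along a semigroup. In place of the exponential decay that positive curvature gives there, we use the monotonicity of a family of bilinear forms. Fix $\phi$ and $\eta$ as in Theorem~\ref{thm:entropy}, and define
\[
Q_t(u,v)=\int_M\frac{\nabla\cS_tu\cdot\nabla\cS_tv}{\cP_t\phi+\eta}.
\]
This makes sense for $u,v\in L^2$ if $t>0$, and for $u,v\in W^{1,2}$ if $t=0$.

\begin{lemma}\label{lem:forms}
For all $u\in W^{1,2}$ and $v\in L^2$,
\[
\int_0^\infty|Q_t(u,v)|\dd t\le\Big(2\,Q_0(u,u)\int_0^\infty t\,Q_t(v,v)\dd t\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:gradS} and the Cauchy--Schwarz inequality for the kernel of $\cP_s$,
\[
|\nabla\cS_{t+s}v|^2\le\big(\cP_s|\nabla\cS_tv|\big)^2\le\cP_s\Big(\frac{|\nabla\cS_tv|^2}{\cP_t\phi+\eta}\Big)\,(\cP_{t+s}\phi+\eta).
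\]
Dividing by the last factor and integrating, we find that $Q_{t+s}(v,v)\le Q_t(v,v)$. This holds for all $v\in L^2$ when $t>0$, and for all $v\in W^{1,2}$ when $t=0$.

On $(0,\infty)$ the map $t\mapsto\nabla\cS_tv$ is $C^1$ with values in $L^2$, by the spectral theorem, and $t\mapsto\cP_t\phi$ is $C^1$ with values in $L^\infty$, by \eqref{eq:sub}. So $q_t=-\partial_tQ_t$ exists, and by the monotonicity just proved it is a positive semidefinite symmetric form on $L^2$. Since $Q_t\to0$ as $t\to\infty$, we have $Q_t=\int_t^\infty q_s\dd s$. By Tonelli's theorem and the Cauchy--Schwarz inequality, first for $q_s$ and then in $s$,
\begin{align*}
\int_0^\infty|Q_t(u,v)|\dd t&\le\int_0^\infty s\,|q_s(u,v)|\dd s\\
&\le\Big(\int_0^\infty q_s(u,u)\dd s\Big)^{1/2}\Big(\int_0^\infty s^2q_s(v,v)\dd s\Big)^{1/2}.
\end{align*}
The first integral on the last line is at most $Q_0(u,u)$. The second one equals $2\int_0^\infty t\,Q_t(v,v)\dd t$.
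\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Write $\Phi=\Phi_\eta$, $g=\cA^{-1}\phi$, $u_t=\cS_tg$ and $v_t=\cS_t\phi=\cA u_t$. Then $u_t\ge0$ and $0\le v_t\le1$. Set $E(t)=\int_M\Phi(v_t)$. The function $\Phi''$ is bounded and continuous, and $t\mapsto v_t$ is smooth from $(0,\infty)$ to $L^2$. Hence $E$ is continuous on $[0,\infty)$, is $C^2$ on $(0,\infty)$ and vanishes at infinity. Moreover $\Phi'(v_t)\in W^{1,2}$.

Since $\cA^2=\kappa^2+\cL$ and $v_t\le\cP_t\phi$,
\[
E''(t)=\langle\cA^2v_t,\Phi'(v_t)\rangle+\int_M\Phi''(v_t)\,|\partial_tv_t|^2\ge\int_M\frac{|\nabla v_t|^2}{v_t+\eta}\ge Q_t(\phi,\phi).
\]
So $E$ is convex, nonnegative and nonincreasing. Taylor's formula gives $\int_a^b(t-a)E''(t)\dd t\le E(a)$ for $0<a<b$. In the limit,
\begin{equation}\label{eq:second}
\int_0^\infty t\,Q_t(\phi,\phi)\dd t\le E(0).
\end{equation}

For the first derivative we use the identity $-\partial_tv_t=\cA^2u_t$, which yields
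\[
-E'(t)=\int_M\frac{\nabla u_t\cdot\nabla v_t}{v_t+\eta}+\kappa^2\int_Mu_t\,\Phi'(v_t).
\]
By \eqref{eq:PS}, $0\le\cP_t\phi-v_t\le\kappa t$. Also $\Phi'(s)\le s/\eta$. Therefore
\[
-E'(t)\le Q_t(g,\phi)+\frac{\kappa t}{\eta^2}\,\|\cA u_t\|_2\|\cA v_t\|_2+\frac{\kappa^2}{\eta}\,\langle u_t,v_t\rangle .
\]
By the spectral theorem, $\int_0^\infty t\|\cA\cS_t\psi\|_2^2\dd t=\|\psi\|_2^2/4$ for every $\psi\in L^2$, and $\int_0^\infty\langle u_t,v_t\rangle\dd t=\|g\|_2^2/2$. Since $\kappa\|g\|_2\le\|\phi\|_2$ and $\eta\le1/2$, the last two terms have total integral at most $\kappa\|g\|_2\|\phi\|_2/(2\eta^2)$. By Lemma~\ref{lem:forms} and \eqref{eq:second}, the integral of the first term is at most
\[
\big(2\,Q_0(g,g)\,E(0)\big)^{1/2}\le Q_0(g,g)+E(0)/2 .
\]
Hence $E(0)\le2Q_0(g,g)+\kappa\eta^{-2}\|g\|_2\|\phi\|_2$, which is the assertion.
\end{proof}

\section{Characterisation of $\hR$ via atoms and maximal functions}\label{s:main}

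The following decomposition is due to \cite{OSS} for the Euclidean half-Laplacian, and to \cite[Theorem 1.3]{CJLL} for general sub-Markovian semigroups and $\phi\in L^1\cap L^2$. We need it in $L^1$, so we include a proof, which follows the penalisation argument of \cite{CJLL}.

\begin{lemma}\label{lem:obstacle}
Let $\phi\in L^1$ be nonnegative and let $\lambda>0$. There exist nonnegative $w,b\in L^1$ such that $\phi=b+\cA w$ and, a.e.,
\[
b\le\lambda,\qquad b=\lambda\ \text{ on }\{w>0\},\qquad b\ge\phi\ \text{ on }\{w=0\}.
\]
Moreover $\|b\|_1+\kappa\|w\|_1=\|\phi\|_1$ and $\kappa w\le\|\phi\|_\infty$.
\end{lemma}

\begin{proof}
For each integer $m\ge1$, the map $w\mapsto(m+\cA)^{-1}[\phi+(mw-\lambda)^+]$ preserves the positive cone of $L^1$ and has Lipschitz constant at most $m/(m+\kappa)$. Its fixed point $w_m$ satisfies
\[
\phi=b_m+\cA w_m,\qquad b_m=\min\{mw_m,\lambda\}.
\]
Integration gives $\|b_m\|_1\le\|\phi\|_1$, so $(b_m)$ is bounded in $L^2$.

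The function $u=w_{m+1}-w_m=\cA^{-1}(b_m-b_{m+1})$ lies in $W^{1,2}$. Where $u>0$ we have $b_{m+1}\ge b_m$, so $\langle\cA u,u^+\rangle\le0$. But
\[
\langle u-\cS_tu,u^+\rangle\ge\langle u^+-\cS_tu^+,u^+\rangle\ge(1-\e^{-\kappa t})\|u^+\|_2^2,
\]
whence $\langle\cA u,u^+\rangle\ge\kappa\|u^+\|_2^2$. Thus $u\le0$, and $w_m$ decreases to some $w\ge0$.

Let $b$ be a weak limit point of $(b_m)$ in $L^2$. Then $0\le b\le\lambda$, $b\in L^1$ and $w=\cA^{-1}(\phi-b)$. On $\{w>0\}$ we have $b_m\ge\min\{mw,\lambda\}\to\lambda$, so $b=\lambda$ there. As $t\to0$, the quotients $(w-\cS_tw)/t$ tend to $\phi-b$ in $L^1$. They are nonpositive on $\{w=0\}$, so $b\ge\phi$ there. The last two assertions follow from $\kappa w=\kappa\cA^{-1}(\phi-b)$.
\end{proof}

The next proposition is the core of the argument.

\begin{proposition}\label{prp:bounded}
If $f\in\hR\cap L^\infty$, then $\|f\|_{\at,2}\le C\|f\|_{\hR}$.
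\end{proposition}

\begin{proof}
Assume that $f\ne0$. Let $\Lambda\ge2$ be a number to be chosen, and set $\lambda_k=\Lambda^{-k}\|f\|_\infty$ for $k\ge0$. Until $\Lambda$ is chosen, constants do not depend on it.

\emph{The construction.} Put $f_0=f$. Given $f_k\in L^1$ with $|f_k|\le\lambda_k$, apply Lemma~\ref{lem:obstacle} at height $\lambda_{k+1}$ to its positive and negative parts:
\[
f_k^\pm=b_{k,\pm}+\cA w_{k,\pm}.
\]
Then define $f_{k+1}=b_{k,+}-b_{k,-}$, so that $|f_{k+1}|\le\lambda_{k+1}$. All the $w_{k,\pm}$ lie in $W^{1,2}$. Write
\[
\Omega_{k,\pm}=\{w_{k,\pm}>0\},\qquad\Omega_k=\Omega_{k,+}\cup\Omega_{k,-},\qquad m_k=\min\{b_{k,+},b_{k,-}\}.
\]
The loss of $L^1$ norm at this step is
\begin{equation}\label{eq:delta}
\delta_k:=\|f_k\|_1-\|f_{k+1}\|_1=2\|m_k\|_1+\kappa\|w_{k,+}\|_1+\kappa\|w_{k,-}\|_1 .
\end{equation}
In particular $\delta_k\ge0$ and $\sum_k\delta_k\le\|f\|_1$. Set
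\[
s_k=\lambda_k^{-1}\|f_k\|_2^2,\qquad e_k=s_{k+1}+\delta_k .
\]
Each $s_k$ is at most $\|f\|_1$, and our aim is to bound their sum.

Since $b_{k,+}b_{k,-}\le\lambda_{k+1}m_k$, and $b_{k,\pm}=\lambda_{k+1}$ on $\Omega_{k,\pm}$,
\begin{equation}\label{eq:size}
\lambda_{k+1}^2\,\mu(\Omega_k)\le\|b_{k,+}\|_2^2+\|b_{k,-}\|_2^2\le\lambda_{k+1}e_k .
\end{equation}
The set $N_k=\{m_k\ge\lambda_{k+1}/2\}$ contains $\Omega_{k,+}\cap\Omega_{k,-}$, and $\lambda_{k+1}\mu(N_k)\le\delta_k$ by \eqref{eq:delta}. With the conventions $N_{-1}=\emptyset$ and $\delta_{-1}=0$, define
\[
Z_k=N_k\cup N_{k-1}\cup\bigcup_{0\le j\le k-2}\Omega_j .
\]
Then
\begin{equation}\label{eq:Z}
\lambda_k\,\mu(Z_k)\le\Lambda\delta_k+\delta_{k-1}+\sum_{0\le j\le k-2}\Lambda^{j+1-k}e_j .
\end{equation}
The set $\Omega_{k-1}$ is left out of $Z_k$, so every $e_j$ here carries a factor at most $1/\Lambda$.

\emph{Comparison with $\cR f$.} We claim that
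\begin{equation}\label{eq:claim}
|\cR f_k^+|\le|\cR f|+|\cR b_{k,+}|+|\cR b_{k,-}|\qquad\text{a.e.\ on }\{f_k^+\le\lambda_k/2\}\setminus Z_k,
\end{equation}
where $\cR f_k^+$ means $\cR(f_k^+)$. Take $x$ in this set, ignoring null sets. If $x\notin\Omega_{k,+}$, then $\cR f_k^+(x)=\cR b_{k,+}(x)$ by locality, and we are done.

Suppose that $x\in\Omega_{k,+}$. Then $x\notin\Omega_{k,-}$, because $x\notin N_k$. By locality and Lemma~\ref{lem:obstacle},
\[
\cR f_k^+(x)=\cR f_k(x)+\cR b_{k,-}(x),\qquad f_k^-(x)\le\lambda_{k+1}\le\lambda_k/2 .
\]
In particular $|f_k(x)|\le\lambda_k/2$. If $k\ge1$ and $x$ were in $\Omega_{k-1}$, then the larger of $b_{k-1,\pm}(x)$ would equal $\lambda_k$. This would give $m_{k-1}(x)=\lambda_k-|f_k(x)|\ge\lambda_k/2$, contrary to $x\notin N_{k-1}$. So $x$ lies in none of the sets $\Omega_j$ with $j<k$. Since
\[
\cR f-\cR f_k=\sum_{j<k}\nabla(w_{j,+}-w_{j,-}),
\]
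locality gives $\cR f_k(x)=\cR f(x)$. This proves \eqref{eq:claim}.

\emph{Summation.} We apply Corollary~\ref{cor:key} to $f_k^+$, with $\lambda=\lambda_k$. Let
\[
r_k=\lambda_k^{-1}\int_M\min\{|\cR f|,\lambda_k\}^2 .
\]
By \eqref{eq:claim}, \eqref{eq:size} and the contractivity of $\cR$ on $L^2$,
\[
\int_{\{f_k^+\le\lambda_k/2\}}\min\{|\cR f_k^+|,\lambda_k\}^2\le3\lambda_kr_k+3\lambda_{k+1}e_k+\lambda_k^2\,\mu(Z_k).
\]
Next, $\cA^{-1}f_k^+=w_{k,+}+\cA^{-1}b_{k,+}$ and $\kappa w_{k,+}\le\lambda_k$. By \eqref{eq:delta} and \eqref{eq:size},
\[
\kappa^2\|\cA^{-1}f_k^+\|_2^2\le2\lambda_k\delta_k+2\lambda_{k+1}e_k .
\]
By symmetry, the same estimates hold for $f_k^-$. Adding them and using \eqref{eq:Z}, we obtain
\[
s_k\le C_0\Big(r_k+\Lambda\delta_k+\delta_{k-1}+\Lambda^{-1}e_k+\sum_{0\le j\le k-2}\Lambda^{j+1-k}e_j\Big),
\]
with an absolute constant $C_0\ge1$.

For $y\ge0$, summing two geometric series gives $\sum_k\lambda_k^{-1}\min\{y,\lambda_k\}^2\le4y$. Hence $\sum_kr_k\le4\|\cR f\|_1$. Let $\Sigma_K=\sum_{k=0}^Ks_k$. Then $\sum_{k=0}^Ke_k\le\Sigma_K+2\|f\|_1$, so
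\[
\Sigma_K\le C_0\Big(4\|\cR f\|_1+(\Lambda+1)\|f\|_1+\frac3\Lambda\big(\Sigma_K+2\|f\|_1\big)\Big).
\]
We now choose $\Lambda=6C_0$, absorb $\Sigma_K/2$ into the left-hand side and let $K\to\infty$. This gives
\begin{equation}\label{eq:sum}
\sum_k(s_k+e_k)\le C\|f\|_{\hR}.
\end{equation}

\emph{The atoms.} We have $f_k-f_{k+1}=\cA(w_{k,+}-w_{k,-})$, and $w_{k,+}-w_{k,-}$ vanishes outside $\Omega_k$. So $f_k-f_{k+1}$ is $c_k$ times a $2$-atom, where, by \eqref{eq:size},
\[
c_k=\mu(\Omega_k)^{1/2}\|f_k-f_{k+1}\|_2\le(\Lambda e_ks_k)^{1/2}+e_k .
\]
By \eqref{eq:sum}, $\sum_kc_k\le C\|f\|_{\hR}$. The series $\sum_k(f_k-f_{k+1})$ converges in $L^1$ by Lemma~\ref{lem:atom}. Its sum is $f$, because $\|f_k\|_\infty\to0$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $M$ be a complete connected weighted Riemannian manifold satisfying \eqref{eq:curv}. For all $f\in L^1$, with $g=\cA^{-1}f$,
\[
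\|f\|_{\hR}\ \asymp\ \|\cN g\|_1+\kappa\|g\|_1\ \asymp\ \|g\|_{M^{1,1}}\ \asymp\ \|f\|_{\at,\infty}\ \asymp\ \|f\|_{\at,2},
\]
with absolute constants. In particular, if one of these quantities is finite, then so are the others.
\end{theorem}

\begin{proof}
We know that $\|f\|_{\hR}\le C\|f\|_{\at,2}\le C\|f\|_{\at,\infty}$, by Corollary~\ref{cor:easy}. Three more inequalities close the circle.

\emph{First, $\|\cN g\|_1+\kappa\|g\|_1\le C\|f\|_{\hR}$.} Let $f\in\hR$, and recall that $\kappa\|g\|_1\le\|f\|_1$. For $\lambda>0$, write $f^\pm=b_\pm+\cA w_\pm$ by Lemma~\ref{lem:obstacle}, and set $f_\lambda=b_+-b_-$ and $g_\lambda=\cA^{-1}f_\lambda$. Then $|f_\lambda|\le\lambda$ and $\|f_\lambda\|_1\le\|f\|_1$.

The function $g-g_\lambda=w_+-w_-$ lies in $W^{1,1}_{\mathrm{loc}}$ and vanishes outside a set $\Omega$ of measure at most $\|f\|_1/\lambda$. By locality,
\[
\|\cR f_\lambda\|_1\le\|\cR f\|_1+\mu(\Omega)^{1/2}\|f_\lambda\|_2\le\|\cR f\|_1+\|f\|_1 .
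\]
Proposition~\ref{prp:bounded} and Corollary~\ref{cor:easy} now give $\|\cN g_\lambda\|_1\le C\|f\|_{\hR}$.

Since $b_\pm\ge\min\{f^\pm,\lambda\}$ and $\|b_\pm\|_1\le\|f^\pm\|_1$, we have $f_\lambda\to f$ in $L^1$ as $\lambda\to\infty$. Along a sequence, therefore, $g_\lambda\to g$ a.e. By Fatou's lemma $\cN g\le\liminf\cN g_\lambda$ a.e., and a second use of Fatou's lemma gives the required bound.

\emph{Second, $\|g\|_{M^{1,1}}\le12\,(\|\cN g\|_1+\kappa\|g\|_1)$.} Let $x\ne y$ and $t=8d(x,y)^2$. Suppose that $t\le\kappa^{-2}$, and let $s\in[t/2,t]$. By \ref{en:grad} and duality,
\[
\|h_s(x,\cdot)-h_s(y,\cdot)\|_1\le2s^{-1/2}d(x,y)\le1 .
\]
So $\min\{h_s(x,\cdot),h_s(y,\cdot)\}$ has integral at least $1/2$. Integrate the inequality $|g(x)-g(y)|\le|g(z)-g(x)|+|g(z)-g(y)|$ in $z$ against this function, and then in $s\in[t/2,t]$. The result is
\[
\frac t4\,|g(x)-g(y)|\le t^{3/2}\big(\cN g(x)+\cN g(y)\big).
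\]
If instead $t>\kappa^{-2}$, then $|g(x)-g(y)|\le\sqrt t\,\kappa(|g(x)|+|g(y)|)$. In both cases \eqref{eq:Haj} holds with $\rho=12(\cN g+\kappa|g|)$.

\emph{Third, $\|f\|_{\at,\infty}\le14\,\|g\|_{M^{1,1}}$.} We use Lipschitz truncation, as in \cite{Ha}. Let $\rho\in L^1$ satisfy $\rho\ge\kappa|g|$ and \eqref{eq:Haj}, and set $\rho=\infty$ on the exceptional null set. For $k\in\mathbb Z$, the restriction of $g$ to $\{\rho\le2^k\}$ is $2^{k+1}$-Lipschitz and bounded by $2^k/\kappa$. By McShane's theorem and truncation, it has an extension $g_k$ to $M$ with the same bounds; we take $g_k=0$ if the set is empty.

The function $w_k=g_{k+1}-g_k$ vanishes outside $\{\rho>2^k\}$, and
\[
\big(|\nabla w_k|^2+\kappa^2w_k^2\big)^{1/2}\le7\cdot2^k .
\]
So $\cA w_k$ is $c_k$ times an $\infty$-atom, where $c_k=7\cdot2^k\mu(\{\rho>2^k\})$, and $\sum_kc_k\le14\|\rho\|_1$. Now $g_k\to0$ uniformly as $k\to-\infty$, and $g_k\to g$ a.e.\ as $k\to\infty$. Hence $g=\sum_kw_k$, with absolute convergence in $L^1$. By Lemma~\ref{lem:atom}, $\sum_k\cA w_k$ converges in $L^1$ to some $\tilde f$, and $\cA^{-1}\tilde f=g$. As $\cA^{-1}$ is injective, $\tilde f=f$.
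\end{proof}

We end this section by noting that $\hR$ serves as an endpoint for dimension-free $L^p$ estimates.

\begin{corollary}
Let $T$ be a linear contraction on $L^2$ with $\|Tf\|_1\le\|f\|_{\hR}$ for all $f\in\hR\cap L^2$. Then $T$ is bounded on $L^p$ for $1<p<2$, with a bound depending only on $p$.
\end{corollary}

\begin{proof}
It suffices to consider nonnegative $f\in L^1\cap L^\infty$. Fix $\lambda>0$, and let $\phi_j=f\mathbf 1_{\{2^{j-1}\lambda<f\le2^j\lambda\}}$ for $j\ge1$. Starting from $\phi_j$, apply Lemma~\ref{lem:obstacle} $2j$ times, each time to the bounded part of the previous step and at half the previous height. Each step removes a $2$-atom with coefficient at most $3\|\phi_j\|_1$. What remains is bounded by $2^{-j}\lambda$ and has integral at most $\|\phi_j\|_1$. Summing over $j$, we get $f=a+b$, where
\[
\|a\|_{\at,2}\le C\int_{\{f>\lambda\}}f\,\Big(1+\log\frac f\lambda\Big),\qquad
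\|b\|_2^2\le2\int_Mf\min\{f,\lambda\}.
\]
By Corollary~\ref{cor:easy}, $\mu(\{|Tf|>2\lambda\})\le C\lambda^{-1}\|a\|_{\at,2}+\lambda^{-2}\|b\|_2^2$. Multiply by $\lambda^{p-1}$ and integrate in $\lambda$.
\end{proof}

\section{Global Hardy spaces, and the heat and Poisson maximal functions}\label{s:poisson}

Theorem~\ref{thm:main}, Corollary~\ref{cor:easy} and the inequality $|\cP_tf|\le|\cS_tf|+t\cB|f|$, which follows from \eqref{eq:PS}, give at once the local form of \eqref{eq:SW}.

\begin{corollary}\label{cor:local}
For all $f\in\hR$ and $\tau>0$,
\[
\Big\|\sup_{0<t\le\tau}|\cP_tf|\Big\|_1\le C\big(\|f\|_1+\|\cR f\|_1\big)+\kappa\tau\|f\|_1 .
\]
\end{corollary}

\begin{remark}
If $V=0$ and the injectivity radius is positive, then $\hR=\mathfrak h^1(M)$ by \cite{MVe,MMVV}. Corollary~\ref{cor:local} and the Poisson characterisation of \cite{MMV} give a new proof of the harder inclusion $\hR\subseteq\mathfrak h^1(M)$.
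\end{remark}

We turn to the global Riesz transform $\nabla\cL^{-1/2}$, which sends $\cL^{1/2}g$ to $\nabla g$. By a \emph{homogeneous atom} we mean a function $\cL^{1/2}w$, where $w\in W^{1,2}$ vanishes outside a set $\Omega$ of finite positive measure and $\|\nabla w\|_\infty\le\mu(\Omega)^{-1}$.

\begin{theorem}\label{thm:global}
Let $g\in W^{1,1}$ belong to the $L^1$ domain of $\cL^{1/2}$, and let $f=\cL^{1/2}g$. There exist homogeneous atoms $\cL^{1/2}w_j$ and numbers $c_j$ such that
\[
f=\sum_jc_j\,\cL^{1/2}w_j,\qquad\nabla g=\sum_jc_j\nabla w_j
\]
in $L^1$, and
\[
\Big\|\sup_{t>0}|\cP_tf|\Big\|_1+\sum_j|c_j|\le C\big(\|f\|_1+\|\nabla g\|_1+\kappa\|g\|_1\big).
\]
If $\Ric+\Hess V\ge0$, then the term $\kappa\|g\|_1$ can be omitted.
\end{theorem}

\begin{proof}
The function $\cA g=f+\cB g$ has norm at most $\|f\|_1+\kappa\|g\|_1+\|\nabla g\|_1$ in $\hR$. By Theorem~\ref{thm:main}, $\cA g=\sum_jc_j\cA w_j$, with $\infty$-atoms $\cA w_j$ and the stated bound on $\sum_j|c_j|$. Then $g=\sum_jc_jw_j$ in $W^{1,1}$. Subtracting $\cB g=\sum_jc_j\cB w_j$, we get the series for $f$. The maximal estimate follows from Lemma~\ref{lem:atom}.

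If $\Ric+\Hess V\ge0$, then \eqref{eq:curv} holds for every $\kappa>0$. We choose $\kappa$ so that $\kappa\|g\|_1\le\|f\|_1+\|\nabla g\|_1$, the case where the right-hand side vanishes being trivial.
\end{proof}

\begin{remark}
The last assertion covers the Gauss measure. The theorem also applies to the manifolds with bounded geometry and spectral gap studied in \cite{MMVV}. It is shown there that every $f$ in the global Riesz--Hardy space has the above form, with $\|g\|_1$ controlled by $\|\nabla g\|_1$ up to a constant depending on $M$. So that space has a decomposition into homogeneous atoms. This is compatible with the absence of an atomic characterisation in the usual sense, proved in \cite{MMVV}, since our atoms need not have compact support.
\end{remark}

From now on $M=\RR^n$ and $V=0$. Let $\|f\|_{\at}$ be the infimum of $\sum_j|c_j|$ over all representations $f=\sum_jc_ja_j$ with homogeneous atoms $a_j$.

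\begin{corollary}\label{cor:euclid}
For all $n\ge1$ and all $f\in H^1(\RR^n)$,
\[
\|f\|_{\at}\asymp\|f\|_1+\|Rf\|_1,\qquad\Big\|\sup_{t>0}|\cP_tf|\Big\|_1\le C\big(\|f\|_1+\|Rf\|_1\big),
\]
with constants independent of $n$.
\end{corollary}

\begin{proof}
Give $H^1(\RR^n)$ the norm $\|f\|_1+\|Rf\|_1$. The functions whose Fourier transform lies in $C_c^\infty(\RR^n\setminus\{0\})$ are dense \cite[Chapter VII, \S3]{S2}. So $f$ is the sum of a series of such functions whose norms add up to at most twice the norm of $f$. Theorem~\ref{thm:global} applies to each term, and gives both upper bounds.

Conversely, let $f=\sum_jc_j\cL^{1/2}w_j$ with homogeneous atoms. Taking Fourier transforms, we see that $Rf=\sum_jc_j\nabla w_j$. Lemma~\ref{lem:atom} then yields $\|f\|_1+\|Rf\|_1\le C\sum_j|c_j|$.
\end{proof}

Finally we show that the maximal inequality in Corollary~\ref{cor:euclid} can be neither reversed nor transferred to the heat semigroup uniformly in $n$.

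\begin{proposition}
For every $n\ge2$ there exist nonzero $f_1,f_2\in H^1(\RR^n)$ such that
\[
\|Rf_1\|_1\ge c\sqrt n\,\Big\|\sup_{t>0}|\cP_tf_1|\Big\|_1,\qquad
\Big\|\sup_{t>0}|\cH_tf_2|\Big\|_1\ge cn^{1/4}\big(\|f_2\|_1+\|Rf_2\|_1\big).
\]
\end{proposition}

\begin{proof}
Let $h_t(x)=(4\pi t)^{-n/2}\e^{-|x|^2/(4t)}$, and let $p_t=\int_0^\infty\sigma_t(s)h_s\dd s$ be the Poisson kernel.

Take $f_1=\cL^{1/2}p_1$. Since $\|\partial_t^2p_t\|_1\le\int_0^\infty|\partial_t^2\sigma_t(s)|\dd s=Ct^{-2}$,
\[
\Big\|\sup_{t>0}|\cP_tf_1|\Big\|_1=\Big\|\sup_{t>1}|\partial_tp_t|\Big\|_1\le\int_1^\infty\|\partial_t^2p_t\|_1\dd t\le C .
\]
The second moment of $h_s$ is $2ns$. So, for $s\le1$, at least half of the mass of $h_s$ lies in the ball $\{|x|\le2\sqrt n\}$, and $p_1$ gives this ball mass at least $c$. As $p_1$ is radially decreasing, integration by parts in polar coordinates gives
\[
\|Rf_1\|_1=\|\nabla p_1\|_1=(n-1)\int_{\RR^n}\frac{p_1(x)}{|x|}\dd x\ge c\sqrt n .
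\]

Now take $f_2=\cL^{1/2}h_1$. We have $\|Rf_2\|_1=\|\nabla h_1\|_1\le\sqrt{n/2}$ and $\|\cL h_1\|_1\le n$. Hence
\[
\|f_2\|_1\le C\int_0^\infty\|h_1-h_{1+s}\|_1\,s^{-3/2}\dd s\le C\int_0^\infty\min\{2,ns\}\,s^{-3/2}\dd s\le C\sqrt n .
\]
Let $F=\sup_{t>0}|\cH_tf_2|$. For $t\ge1$, Fourier inversion shows that
\[
h_t=\pi^{-1/2}\int_t^\infty(r-t)^{-1/2}\,\cH_{r-1}f_2\dd r .
\]
As in \cite[Section 2.1]{ABT}, it follows that $|h_t-h_{t+s}|\le4\sqrt{s/\pi}\,F$ for all $s>0$.

Suppose that $2n\le|x|^2\le4n$, and choose $t=|x|^2/(2n)$ and $s=\varepsilon t$, where $\varepsilon=n^{-1/2}$. Then
\[
\frac{h_{t+s}(x)}{h_t(x)}=\exp\Big(-\frac n2\Big[\log(1+\varepsilon)-\frac{\varepsilon}{1+\varepsilon}\Big]\Big)\le\e^{-1/16},
\]
and therefore
\[
F(x)\ge cn^{1/4}h_t(x)=cn^{1/4}\Big(\frac n{2\pi\e}\Big)^{n/2}|x|^{-n}.
\]
Integrating over these $x$ and using Stirling's formula, we conclude that
\[
\|F\|_1\ge cn^{1/4}\,\frac{(n/(2\e))^{n/2}}{\Gamma(n/2)}\ge cn^{3/4}.\qedhere
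\]
\end{proof}

\begin{thebibliography}{MMVV}

\bibitem[ABT]{ABT} L.~Ambrosio, E.~Bru\`e and D.~Trevisan, Lusin type approximation of Sobolev by Lipschitz functions, in Gaussian and $\mathrm{RCD}(K,\infty)$ spaces, \emph{Adv. Math.} \textbf{339} (2018), 426--452.

\bibitem[BD]{BD} N.~Badr and G.~Dafni, An atomic decomposition of the Haj\l asz Sobolev space $M^1_1$ on manifolds, \emph{J. Funct. Anal.} \textbf{259} (2010), 1380--1420.

\bibitem[Ba]{Ba} D.~Bakry, \'Etude des transformations de Riesz dans les vari\'et\'es riemanniennes \`a courbure de Ricci minor\'ee, \emph{S\'eminaire de Probabilit\'es XXI}, Lecture Notes in Math. 1247, Springer, 1987, 137--172.

\bibitem[BE]{BE} D.~Bakry and M.~\'Emery, Diffusions hypercontractives, \emph{S\'eminaire de Probabilit\'es XIX}, Lecture Notes in Math. 1123, Springer, 1985, 177--206.

\bibitem[BGL]{BGL} D.~Bakry, I.~Gentil and M.~Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

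\bibitem[Br]{Br} T.~Bruno, Endpoint results for the Riesz transform of the Ornstein--Uhlenbeck operator, \emph{J. Fourier Anal. Appl.} \textbf{25} (2019), 1609--1631.

\bibitem[Ca]{Ca} A.~P.~Calder\'on, Estimates for singular integral operators in terms of maximal functions, \emph{Studia Math.} \textbf{44} (1972), 563--582.

\bibitem[CD]{CD} A.~Carbonaro and O.~Dragi\v cevi\'c, Bellman function and linear dimension-free estimates in a theorem of Bakry, \emph{J. Funct. Anal.} \textbf{265} (2013), 1085--1104.

\bibitem[CJLL]{CJLL} R.~Chen, R.~Jiang, B.~Li and H.-Q.~Li, The Coulhon--Duong conjecture for the Riesz transform on complete Riemannian manifolds, arXiv:2609.23503.

\bibitem[CW]{CW} R.~R.~Coifman and G.~Weiss, Extensions of Hardy spaces and their use in analysis, \emph{Bull. Amer. Math. Soc.} \textbf{83} (1977), 569--645.

\bibitem[FS]{FS} C.~Fefferman and E.~M.~Stein, $H^p$ spaces of several variables, \emph{Acta Math.} \textbf{129} (1972), 137--193.

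\bibitem[G]{G} D.~Goldberg, A local version of real Hardy spaces, \emph{Duke Math. J.} \textbf{46} (1979), 27--42.

\bibitem[Ha]{Ha} P.~Haj\l asz, Sobolev spaces on an arbitrary metric space, \emph{Potential Anal.} \textbf{5} (1996), 403--415.

\bibitem[HM]{HM} S.~Hofmann and S.~Mayboroda, Hardy and BMO spaces associated to divergence form elliptic operators, \emph{Math. Ann.} \textbf{344} (2009), 37--116.

\bibitem[KS]{KS} P.~Koskela and E.~Saksman, Pointwise characterizations of Hardy--Sobolev functions, \emph{Math. Res. Lett.} \textbf{15} (2008), 727--744.

\bibitem[MMV]{MMV} A.~Martini, S.~Meda and M.~Vallarino, Maximal characterisation of local Hardy spaces on locally doubling manifolds, arXiv:2103.03016.

\bibitem[MMVV]{MMVV} A.~Martini, S.~Meda, M.~Vallarino and G.~Veronelli, Inclusions and noninclusions of Hardy type spaces on certain nondoubling manifolds, arXiv:2207.02532.

\bibitem[MM]{MM} G.~Mauceri and S.~Meda, $BMO$ and $H^1$ for the Ornstein--Uhlenbeck operator, \emph{J. Funct. Anal.} \textbf{252} (2007), 278--313.

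\bibitem[MMS]{MMS} G.~Mauceri, S.~Meda and P.~Sj\"ogren, Endpoint estimates for first-order Riesz transforms associated to the Ornstein--Uhlenbeck operator, arXiv:1002.1240.

\bibitem[MVe]{MVe} S.~Meda and G.~Veronelli, Local Riesz transform and local Hardy spaces on Riemannian manifolds with bounded geometry, arXiv:2008.11460.

\bibitem[MVo]{MVo} S.~Meda and S.~Volpi, Spaces of Goldberg type on certain measured metric spaces, \emph{Ann. Mat. Pura Appl.} \textbf{196} (2017), 947--981.

\bibitem[OSS]{OSS} Y.~Ouyang, D.~Spector and C.~B.~Stockdale, A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\RR^n$, arXiv:2608.18068.

\bibitem[P]{P} P.~Portal, Maximal and quadratic Gaussian Hardy spaces, \emph{Rev. Mat. Iberoam.} \textbf{30} (2014), 79--108.

\bibitem[S1]{S1} E.~M.~Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Princeton University Press, 1970.

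\bibitem[S2]{S2} E.~M.~Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem[SW]{SW} E.~M.~Stein and G.~Weiss, On the theory of harmonic functions of several variables. I, \emph{Acta Math.} \textbf{103} (1960), 25--62.

\bibitem[T]{T} M.~Taylor, Hardy spaces and bmo on manifolds with bounded geometry, \emph{J. Geom. Anal.} \textbf{19} (2009), 137--190.

\end{thebibliography}

\end{document}
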